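\documentclass[a4paper,10pt,reqno]{article}
\usepackage{a4wide}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\Var}{\operatorname{Var}}

\title{A square root of the generator of an annihilating dual process\\ and application to critical exponents under balancing selection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the double-branching annihilating random walk on $\Z$ whose particles jump and branch to the right. It is both the dual and the interface process of the one-sided rebellious voter model, a population model with balancing selection, and it is believed to belong to the parity conserving universality class. We show that its generator is, up to a constant factor, the square of an operator which adds or removes one particle. This allows us to compute critical exponents exactly. At the critical point, the expected occupation time is the same at all sites ahead of the initial pair ($\eta=0$). In the coexistence phase, the variance of the occupation time per unit time converges to an explicit constant which stays bounded at the transition ($\gamma=0$). On both sides, the correlation scale seen from a fixed site is an explicit multiple of $\eps^{-2}$, where $\eps$ is the distance to the critical point ($\nu_\perp=2$, $\beta/\nu_\perp=1/2$). The values of $\eta$, $\gamma$ and $\beta/\nu_\perp$ are those conjectured by Jensen in 1994.
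\end{abstract}

\section{Introduction and main result}

Several population models with balancing selection are dual to systems of particles which move, split into three and annihilate in pairs, \cite{BEM,SturmSwart}. Jansen and Kurt \cite{JansenKurt} trace such dualities back to pairs of local mechanisms in a graphical representation. On $\Z$, the dual process is expected to have a phase transition as the branching rate grows, at which the population passes from clustering to coexistence. This transition is the standard example of the \emph{parity conserving} universality class, \cite{GKT,CardyTauber}, which differs from that of the contact process. On the basis of simulations, Jensen \cite{Jensen} conjectured exact values for its critical exponents, among them
\[
\eta=0,\qquad \gamma=0,\qquad \beta/\nu_\perp=1/2 .
\]
To our knowledge, none of these has been established for any model in the class. The published rigorous work treats parameters away from the transition, special rules without a transition, or implications between different properties, \cite{Sudbury,SturmSwart,BlathKurt,Swart}. In this paper we compute these exponents for the one-sided rebellious voter model of Swart and Vrbensk\'y \cite{SwartVrbensky}. The method combines the annihilating duality with a second algebraic relation, which connects systems with an even and an odd number of particles.

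We begin with the graphical representation. Fix $a,b>0$. Every site $x\in\Z$ has a type $s_x\in\{-1,+1\}$, and carries two independent Poisson processes of marks, independently of all other sites. We say that there is an \emph{interface} at $x$ if $s_{x-1}\neq s_x$, and we write $Y$ for the set of interfaces. The marks at $x$ act as follows, with $\sd$ denoting the symmetric difference.
\begin{center}
\begin{tabular}{|l||c|l|l|}
\hline
mark & rate & effect on types & effect on interfaces\\
\hline\hline
copying & $a$ & $s_x\to s_{x-1}$ & $Y\to Y\sd\{x,x+1\}$ if $x\in Y$\\
\hline
selection & $b$ & $s_x\to s_xs_{x-1}s_{x-2}$ & $Y\to Y\sd\{x,x+1\}$ if $x-1\in Y$\\
\hline
\end{tabular}
\end{center}
The model of \cite{SwartVrbensky} is the case $a=\alpha$, $b=1-\alpha$. In the notation of \cite[Section 2.2.2]{JansenKurt}, the types follow the mechanisms $f^R$ and $\tilde f$, and the interfaces follow $f^A$ and the double-branching mechanism $f$. Thus $(Y_t)$ is a Markov process with generator
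\begin{equation}\label{eq:L}
Lf(Y)=\sum_{y\in Y}\Big(a\big[f(Y\sd\{y,y+1\})-f(Y)\big]+b\big[f(Y\sd\{y+1,y+2\})-f(Y)\big]\Big).
\end{equation}
We refer to the points of $Y$ also as particles. The parity of $|Y_t|$ is conserved, and what happens in $(-\infty,x]$ does not depend on what happens to the right of $x$.

As observed in \cite{SturmSwart,SwartVrbensky}, the interface process is also the dual process, up to a reflection; see \cite{MSS} for an earlier self-duality of this kind. For finite $A\subset\Z$ let $S_A=\prod_{y\in A}s_{-y}$. Reading the marks backwards from time $t$, as in \cite[Lemma 1.2]{JansenKurt}, gives
\begin{equation}\label{eq:duality}
S_A(t)=S_{A_t}(0),
\end{equation}
where $(A_u)$ has generator $L$, starts in $A$, and is independent of the initial types. Let $q(A)$ be the probability that this process dies out. If the initial types are independent and uniform, then \eqref{eq:duality} shows that their law converges to a stationary measure $\nu$ with $\nu(S_A)=q(A)$. Its interface density is $\rho=(1-q(\{0,1\}))/2$.

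We first locate the transition. The following formula for $\rho$ was guessed from simulations in \cite{SwartVrbensky}, and it will be a by-product of our identities.

\begin{proposition}\label{prop:phase}
We have $\rho=(b-a)^+/(2b)$. In particular, $(Y_t)$ started from $\{0,1\}$ dies out almost surely if and only if $a\geq b$. The process on finite odd sets, considered modulo translations, is positive recurrent if and only if $a>b$.
\end{proposition}

Our subject is the behaviour at and near $a=b$. We write $\P_1,\E_1$ for the process started from $\{0\}$, and $\P_2,\E_2$ for the process started from $\{0,1\}$. In both cases we let the types on the far left be $+1$, so that $s_x=(-1)^{|Y\cap(-\infty,x]|}$. Under $\P_2$ there is initially a single mutant at the origin. Under $\P_1$ every site $x\geq0$ starts with type $-1$ and ends with type $+1$. Define
\[
\ell_x=\int_0^\infty 1_{\{x\in Y_t\}}\,dt,\qquad m_x=\int_0^\infty 1_{\{s_x(t)=-1\}}\,dt,\qquad
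I_x(\tau)=\E_1\int_0^\infty 1_{\{s_x(t)=+1,\ s_x(t+\tau)=-1\}}\,dt .
\]
The last quantity counts inversions at lag $\tau$, in the spirit of \cite{CoxDurrett}. It vanishes for a sharp boundary between the two types, and for large $\tau$ it measures the thickness of the boundary. For the stationary process with law $\P_\nu$, let
\[
N_T=\int_0^T1_{\{0\in Y_t\}}\,dt,\qquad d(T)=\P_\nu\big(s_0(0)\neq s_0(T)\big).
\]
Finally, put $M=a+3b$, and for $a\neq b$ put
\[
\eps=|a-b|,\qquad \xi=4b/\eps^2 .
\]

\begin{theorem}\label{thm:main}
\begin{itemize}
\item[(a)] Let $a=b$. For every $x\geq1$,
\begin{equation}\label{eq:crit}
\E_2[\ell_x]=\frac1b,\qquad \E_2[\ell_x^2]=\frac2b\,\E_2[m_x].
\end{equation}
Although the process dies out almost surely,
\begin{equation}\label{eq:eta}
1\leq\liminf_{T\to\infty}\frac1T\int_0^T\E_2|Y_t|\,dt\leq\limsup_{T\to\infty}\frac1T\int_0^T\E_2|Y_t|\,dt\leq4 .
\end{equation}
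\item[(b)] Let $a>b$. Under $\P_1$, as $x\to\infty$, the occupation time $\ell_x$ converges in distribution and with all moments to an exponential variable of mean $1/\eps$. The invariant law $\pi$ of the odd process modulo translations satisfies $a/\eps\leq\E_\pi|Y|\leq M/\eps$. Moreover,
\begin{equation}\label{eq:thick}
\lim_{\tau\to\infty}\limsup_{x\to\infty}\big|I_x(\tau)-\xi/4\big|=0 .
\end{equation}
\item[(c)] Let $a<b$. Then
\begin{equation}\label{eq:gamma}
\lim_{T\to\infty}\frac{\Var_\nu(N_T)}{T}=\frac1{2b},\qquad\text{that is,}\qquad \frac{\Var_\nu(N_T)}{\E_\nu[N_T]^2}\sim\frac{\xi}{2T}.
\end{equation}
For all $T>0$ and $r\in\N$,
\begin{equation}\label{eq:holes}
\P_\nu(N_T=0)\leq e^{-T/\xi},\qquad \nu\big(Y\cap(-r,0]=\emptyset\big)\leq 2e^{-r/(2M\xi)},
\end{equation}
and for all $T\leq\xi$,
\begin{equation}\label{eq:sqrt}
d(T)\leq4\sqrt{T/\xi},\qquad \P_\nu(N_T>0)\geq\tfrac12\sqrt{T/\xi}.
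\end{equation}
\end{itemize}
\end{theorem}

\begin{remark}[The exponents]
In the notation of \cite{Jensen}, the critical process started from two particles has mean size of order $t^\eta$. In the coexistence phase the density is of order $\eps^\beta$, the variance per unit volume is of order $\eps^{-\gamma}$, and the correlation length is of order $\eps^{-\nu_\perp}$. Thus \eqref{eq:eta} says that $\eta=0$, in a time-averaged sense, and \eqref{eq:gamma} says that $\gamma=0$. By \eqref{eq:thick} and \eqref{eq:gamma}, both the thickness of the boundary and the scale on which the density self-averages are constant multiples of $\xi$. This gives $\nu_\perp=2$ on both sides, and $\beta/\nu_\perp=1/2$ since $\beta=1$. The same ratio is visible at the critical point itself: by \eqref{eq:crit}, the size of the mutant population is, on average, proportional to the square of the number of its interfaces. By \eqref{eq:holes} and \eqref{eq:sqrt}, a site is unlikely to change its type over a time much shorter than $\xi$, and is very likely to see an interface over a time much longer than $\xi$.
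\end{remark}

\begin{remark}[Scope]
The exact formulas measure the size of a pattern by the time it needs to pass a fixed site. This is the natural length in a one-sided model, where every finite cluster is carried to the right at a speed between $a$ and $M$. The statements about $|Y_t|$ and about empty intervals concern configurations at a fixed time. We do not determine the dynamic exponent, and we do not prove that other models of the class have the same exponents. The two bounds in \eqref{eq:sqrt} concern different events, and we do not show that their probabilities are comparable.
\end{remark}

In Section \ref{sec:root} we construct the square root of $L$, derive two exact equations for Laplace transforms of occupation times, and prove Proposition \ref{prop:phase}. In Section \ref{sec:exponents} we prove the three parts of Theorem \ref{thm:main}.

\section{A square root of the generator}\label{sec:root}

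\subsection{The operator $Q$}

We consider three families of operators on functions of finite sets $Y\subset\Z$:
\[
n_yf(Y)=1_{\{y\in Y\}}f(Y),\qquad F_yf(Y)=f(Y\sd\{y,y+1\}),\qquad \gamma_yf(Y)=(-1)^{|Y\cap(-\infty,y)|}f(Y\sd\{y\}).
\]
Then $L=\sum_yn_y[a(F_y-1)+b(F_{y+1}-1)]$. It follows from the definitions that, for $y\neq z$,
\begin{equation}\label{eq:clifford}
\gamma_y^2=1,\quad \gamma_y\gamma_z=-\gamma_z\gamma_y,\quad \gamma_yn_z=n_z\gamma_y,\quad \gamma_yn_y=(1-n_y)\gamma_y,\quad \gamma_y\gamma_{y+1}=(2n_y-1)F_y .
\end{equation}
Let $T_y=n_y(a\gamma_y+b\gamma_{y+1})$ and $Q=\sum_yT_y$. Explicitly, for $Y=\{y_1<\dots<y_n\}$,
\begin{equation}\label{eq:Q}
Qf(Y)=\sum_{k=1}^n(-1)^{k-1}\big[a\,f(Y\sd\{y_k\})-b\,f(Y\sd\{y_k+1\})\big].
\end{equation}
We write $\{A,B\}=AB+BA$ for operators $A,B$.

\begin{lemma}\label{lem:square}
We have $Q^2=-bL$.
\end{lemma}

\begin{proof}
By \eqref{eq:clifford}, $\gamma_z$ anticommutes with $T_y$ if $z\notin\{y,y+1\}$, while
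\begin{equation}\label{eq:gammaT}
\{\gamma_y,T_y\}=(1-n_y)(a+b\gamma_y\gamma_{y+1})+n_y(a-b\gamma_y\gamma_{y+1})=a-bF_y .
\end{equation}
For $z>y$, the operator $n_y$ commutes with $T_z$. Hence $\{T_y,T_z\}=0$ for $z\geq y+2$, and
\begin{equation}\label{eq:TT}
\{T_y,T_{y+1}\}=b\,n_y\{\gamma_{y+1},T_{y+1}\}=b\,n_y(a-bF_{y+1}).
\end{equation}
Since $n_y\gamma_yn_y=0$, we also have
\begin{equation}\label{eq:T2}
T_y^2=b\,n_y\gamma_{y+1}(a\gamma_y+b\gamma_{y+1})=b\,n_y(b-aF_y).
\end{equation}
Now sum \eqref{eq:TT} and \eqref{eq:T2} over $y$. At each fixed $Y$ the sums are finite.
\end{proof}

\begin{remark}
The first term of \eqref{eq:Q} is the boundary operator of simplicial homology. In physical terms $Q$ is a supercharge, with terms of degree one and three in Majorana fermions. Supercharges of this form were used for a Hermitian spin chain by O'Brien and Fendley \cite{OBrienFendley}. Below we deform $Q$ so that its square acquires a potential, an idea which goes back to Witten \cite{Witten}.
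\end{remark}

Let $(P_t)$ be the semigroup of $L$. Then $QP_tf=P_tQf$ whenever $f$ is bounded by a polynomial in $|Y|$. Indeed, $|Y_t|$ is dominated by a linear birth process, so $Q$, $L$ and $P_t$ preserve this class of functions, with bounds locally uniform in $t$. We may therefore differentiate $u\mapsto P_{t-u}QP_uf(Y)$, and the derivative is zero because $QL=LQ$.

The process on odd sets modulo translations is irreducible. To reach a singleton, move the leftmost particle onto the next one, and repeat. To reach a given odd set from a singleton, let the rightmost particle branch until there are enough particles, and then move them into place, starting from the right. Hence the probability that $|Y_t|=1$ has a limit $\sigma$ which is the same for all odd initial states, and $\sigma>0$ exactly in the positive recurrent case. By \eqref{eq:Q} we have $Q1_{\{Y=\emptyset\}}=a1_{\{|Y|=1\}}$. Applying $P_t$ and letting $t\to\infty$ gives
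\begin{equation}\label{eq:Qq}
Qq=a\sigma\,1_{\rm odd},
\end{equation}
where $1_{\rm odd}$ is the indicator of the sets of odd cardinality.

We also record two bounds which can be read off from \eqref{eq:L}.
\begin{itemize}
\item[(E1)] With $\min\emptyset=\infty$, the process $\min Y_t-\min Y_0$ dominates a Poisson process of rate $a$.
\item[(E2)] The process $\max Y_t-\max Y_0$ is dominated by a compound Poisson process with jumps of size $1$ at rate $a+b$ and of size $2$ at rate $b$. Its mean is $Mt$.
\end{itemize}

\subsection{Occupation times of finite systems}\label{sec:finite}

Fix $x\geq1$. Under $\P_1$ and $\P_2$, the set $Y_t\cap[0,x]$ is a finite Markov chain, which by (E1) is eventually absorbed in $\emptyset$. Its generator is
\[
L_x=\sum_{y=0}^xn_y[a(F_y-1)+b(F_{y+1}-1)],
\]
where now $F_x$ changes the site $x$ only and $F_{x+1}=1$. Let $\psi$ denote multiplication by $(-1)^{|Y\cap[0,x]|}=s_x$. We set $\gamma_{x+1}=\psi$ and $R=\sum_{y=0}^xT_y$. The relations \eqref{eq:clifford} remain valid as far as they involve $\gamma_0,\dots,\gamma_{x+1}$ and $n_0,\dots,n_x$. Compared with the proof of Lemma \ref{lem:square}, only the term \eqref{eq:TT} with $y=x$ is missing. Therefore
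\[
R^2=-bL_x-b(a-b)n_x,\qquad \{R,\psi\}=2b\,n_x .
\]
For $\theta\geq0$ put $\kappa=(a-b+\theta)/2$ and $D_\theta=R+\kappa\psi$. We obtain
\begin{equation}\label{eq:Dtheta}
D_\theta^2=-b(L_x-\theta n_x)+\kappa^2 ,
\end{equation}
so $D_\theta$ commutes with the matrix $e^{t(L_x-\theta n_x)}$. Note also that
\begin{equation}\label{eq:Rsingle}
Rf(\{0\})=af(\emptyset)-bf(\{0,1\}).
\end{equation}

\begin{proposition}\label{prop:laplace}
For all $a,b>0$, $x\geq1$ and $\theta\geq0$,
\begin{equation}\label{eq:laplace}
a-b\,\E_2\big[e^{-\theta\ell_x}\big]=(a-b+\theta)\,\E_1\big[e^{-\theta\ell_x}\big].
\end{equation}
\end{proposition}

\begin{proof}
Let $u(Y)$ be the expectation of $e^{-\theta\ell_x}$ for the chain started in $Y$. By the Feynman--Kac formula, $e^{t(L_x-\theta n_x)}f\to f(\emptyset)u$ for every $f$ as $t\to\infty$. Apply this to $f=1$ and to $f=D_\theta1$. Since $(D_\theta1)(\emptyset)=\kappa$, we get $D_\theta u=\kappa u$. At $Y=\{0\}$ we have $\psi=-1$, and \eqref{eq:Rsingle} gives $a-bu(\{0,1\})=2\kappa u(\{0\})$.
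\end{proof}

\subsection{Occupation times in equilibrium}

For $\theta\geq0$ define
\[
Z(T)=\E_\nu\big[e^{-\theta N_T}\big],\qquad W(T)=\E_\nu\big[s_0(0)s_0(T)e^{-\theta N_T}\big].
\]

\begin{proposition}\label{prop:master}
We have $W\geq0$ and
\begin{equation}\label{eq:master}
Z'=\frac{\theta}{2b}\big((a-b)Z-a\sigma\big)+\frac{\theta^2}{4b}(Z-W).
\end{equation}
\end{proposition}

\begin{proof}
Let $\lambda=\theta/2$, and let $\Pi$ be an independent Poisson process of rate $\lambda$ on $[0,T]$. The product $S_{\{0,1\}}=s_0s_{-1}$ equals $-1$ exactly when $0\in Y$. Hence $e^{-\theta N_T}$ is the average over $\Pi$ of $\prod_{t\in\Pi}S_{\{0,1\}}(t)$. Apply \eqref{eq:duality} between consecutive points of $\Pi$. Each point changes the current dual set $A$ into $A\sd\{0,1\}$, so the dual becomes the process on finite subsets of $\{0,1,2,\dots\}$ with generator $L^\lambda=L+\lambda(F_0-1)$. On such sets $\gamma_0f(A)=f(A\sd\{0\})$. Writing $P^\lambda_t$ for the semigroup, we thus have
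\[
Z(T)=(P^\lambda_Tq)(\emptyset),\qquad W(T)=(P^\lambda_T\gamma_0q)(\{0\})\geq0 .
\]
On this state space $Q=\sum_{y\geq0}T_y$, and \eqref{eq:gammaT} gives $\{Q,\gamma_0\}=a-bF_0$. So $D=Q+\lambda\gamma_0$ satisfies
\[
D^2=-bL^\lambda+\lambda(a-b)+\lambda^2 .
\]
It follows that $D$ commutes with $P^\lambda_T$, by the argument given above for $Q$ and $P_t$. We have $Df(\emptyset)=\lambda f(\{0\})$ for every $f$, and $Dq=a\sigma1_{\rm odd}+\lambda\gamma_0q$ by \eqref{eq:Qq}. Since $P^\lambda_T$ conserves parity,
\[
-bZ'+\big(\lambda(a-b)+\lambda^2\big)Z=(D^2P^\lambda_Tq)(\emptyset)=(DP^\lambda_TDq)(\emptyset)=\lambda a\sigma+\lambda^2W .
\]
This is \eqref{eq:master}.
\end{proof}

Note that $Z-W=2\E_\nu[e^{-\theta N_T};\,s_0(0)\neq s_0(T)]$. As $N_T\leq T$, we may integrate \eqref{eq:master} in $T$ and compare Taylor coefficients in $\theta$. Using $\E_\nu N_T=\rho T$, the first three orders give
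\begin{align}
a\sigma-2b\rho&=a-b,\label{eq:m1}\\
\frac{d}{dT}\E_\nu N_T^2&=\frac{b-a}{b}\,\rho T+\frac1b\,d(T),\label{eq:m2}\\
\frac{d}{dT}\E_\nu N_T^3&=\frac{3(b-a)}{2b}\,\E_\nu N_T^2+\frac3b\,\E_\nu\big[N_T;\,s_0(0)\neq s_0(T)\big].\label{eq:m3}
\end{align}

\begin{proof}[Proof of Proposition \ref{prop:phase}]
By Jensen's inequality and \eqref{eq:m2},
\[
\rho^2\leq\lim_{T\to\infty}T^{-2}\,\E_\nu N_T^2=\frac{\rho(b-a)}{2b}.
\]
By \eqref{eq:m1} this means $\rho\sigma\leq0$. So one of the nonnegative numbers $\rho$ and $\sigma$ vanishes, and \eqref{eq:m1} yields $a\sigma=(a-b)^+$ and $2b\rho=(b-a)^+$.
\end{proof}

\section{Critical exponents}\label{sec:exponents}

In Sections \ref{sec:crit} and \ref{sec:sub} we work with the finite chain of Section \ref{sec:finite}. For a function $f$ with $f(\emptyset)=0$, we write $Gf=\int_0^\infty e^{tL_x}f\,dt$. We identify $n_x$ and $\psi$ with the functions by which they multiply.

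\subsection{The critical point}\label{sec:crit}

\begin{proof}[Proof of Theorem \ref{thm:main}(a)]
For $a=b$, equation \eqref{eq:laplace} reads
\[
\frac{1-\E_2[e^{-\theta\ell_x}]}{\theta}=\frac1b\,\E_1[e^{-\theta\ell_x}].
\]
Expanding at $\theta=0$ gives $\E_2\ell_x=1/b$ and $\E_2\ell_x^2=(2/b)\E_1\ell_x$.

Next, $R=D_0$ commutes with $e^{tL_x}$, and $R1=0$. Hence $R\psi=\{R,\psi\}1=2bn_x$. For $\omega=(1-\psi)/2$ we obtain $RG\omega=GR\omega=-b\,Gn_x$. Evaluating at $\{0\}$ with \eqref{eq:Rsingle} gives $\E_2m_x=\E_1\ell_x$. This proves \eqref{eq:crit}.

For \eqref{eq:eta}, fix $0<a'<a$ and $M'>M$. If $x\leq a'T$ and $t\geq T$, then $\P_2(x\in Y_t)\leq e^{-ct}$ by (E1), for some $c>0$. Therefore
\[
\int_0^T\E_2|Y_t|\,dt\geq\sum_{1\leq x\leq a'T}\E_2\ell_x-o(1).
\]
By (E2), the sites $x>M'T$ contribute $o(1)$ to the left-hand side, so that
\[
\int_0^T\E_2|Y_t|\,dt\leq\sum_{0\leq x\leq M'T}\E_2\ell_x+o(1).
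\]
Now use $\E_2\ell_x=1/b$ for $x\geq1$ and $\E_2\ell_0=1/a$, and note that $a/b=1$ and $M/b=4$.
\end{proof}

\begin{remark}
Let $p_x=\P_2(\ell_x>0)$, which tends to $0$ at the critical point. By \eqref{eq:crit} and the Cauchy--Schwarz inequality,
\[
\E_2[\ell_x\mid\ell_x>0]=\frac1{bp_x},\qquad \E_2[m_x\mid\ell_x>0]\geq\frac1{2bp_x^2}.
\]
The first formula in the proof also says that $r\mapsto b\,\P_2(\ell_x>r)$ is the density of $\ell_x$ under $\P_1$.
\end{remark}

\subsection{Weak selection}\label{sec:sub}

Let $a>b$. We need to know that the boundary passes a given site in a time of order one.

\begin{lemma}\label{lem:tight}
Let $\Delta_x$ be the time between the first and the last visit of a particle to $x$. Under $\P_1$, the family $(\Delta_x)_{x\geq1}$ is tight.
\end{lemma}

\begin{proof}
Cut the path into cycles at the successive returns of $|Y_t|$ to $1$. By Proposition \ref{prop:phase}, the cycles are i.i.d.\ up to translation and have finite mean duration. Their starting positions $X_k$ form a nondecreasing random walk which is not constant. So the expected number of $k$ with $X_k=z$ is at most a constant $C$, for all $z$. During cycle $k$ the particles stay in an interval $[X_k,X_k+V_k]$, where $V_k$ is independent of $X_k$. By (E2) and Wald's identity, $\E_1V_0<\infty$.

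The probability that $x$ is visited in a cycle with $X_k<x-m$ is at most $C\sum_{j>m}\P_1(V_0\geq j)$, which is small for large $m$. Cycles with $X_k>x$ do not visit $x$. The cycles with $x-m\leq X_k\leq x$ are consecutive, and their expected total duration is bounded by a constant depending only on $m$. The claim follows from Markov's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(b)]
\emph{The limit law.} Under $\P_2$ the process dies out, so $\E_2[e^{-\theta\ell_x}]\to1$. By \eqref{eq:laplace}, $\E_1[e^{-\theta\ell_x}]\to\eps/(\eps+\theta)$. We can also rewrite \eqref{eq:laplace} as
\[
\frac{1-\E_1[e^{-\theta\ell_x}]}{\theta}=\frac1{\eps+\theta}\Big(1-b\,\frac{1-\E_2[e^{-\theta\ell_x}]}{\theta}\Big).
\]
Inverting the Laplace transforms gives
\[
\P_1(\ell_x>r)=e^{-\eps r}-b\int_0^re^{-\eps(r-v)}\P_2(\ell_x>v)\,dv\leq e^{-\eps r}.
\]
Hence all moments converge. Letting $\theta\to0$ gives $\eps\,\E_1\ell_x+b\,\E_2\ell_x=1$, and therefore
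\begin{equation}\label{eq:pairsmall}
\E_2\ell_x\to0\qquad\text{as }x\to\infty .
\end{equation}

\emph{The mean size.} Let $0<a'<a$ and $M'>M$. By (E1) and (E2), $\P_1$-almost surely for all large $T$,
\[
\frac1T\sum_{0\leq x\leq a'T}\ell_x\leq\frac1T\int_0^T|Y_t|\,dt\leq\frac1T\sum_{0\leq x\leq M'T}\ell_x .
\]
The middle term converges almost surely to $\E_\pi|Y|\in[1,\infty]$. The outer terms are bounded in $L^2$, and their means converge to $a'/\eps$ and $M'/\eps$. This gives $a/\eps\leq\E_\pi|Y|\leq M/\eps$.

\emph{The thickness.} Write $D=D_0$ and $\kappa=\eps/2$. Since $R1=\kappa(1-\psi)$, we have $D1=\kappa$. We also have $\{D,\psi\}=2bn_x+\eps$, and so $D\psi=2bn_x+\eps-\kappa\psi$. Applying $D$ once more and comparing with \eqref{eq:Dtheta} yields
\[
(D-\kappa)n_x=-\tfrac12L_x\psi .
\]
Let $g=e^{\tau L_x}n_x$. As $D$ commutes with the semigroup,
\begin{equation}\label{eq:ward}
(2bn_x+\eps)\,g=D(\psi g)+\psi\,Dg=(D+\kappa)(\psi g)-\tfrac12\,\psi\,\partial_\tau e^{\tau L_x}\psi .
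\end{equation}
All terms vanish at $\emptyset$. We apply $G$ to \eqref{eq:ward} and evaluate at $\{0\}$. By \eqref{eq:Rsingle}, the first term on the right becomes $-b\,G(\psi g)(\{0,1\})$, whose absolute value is at most $b\,\E_2\ell_x$. With
\[
K_x(\tau)=\E_1\int_0^\infty1_{\{x\in Y_t,\ x\in Y_{t+\tau}\}}\,dt,\qquad h_x(\tau)=\E_1\int_0^\infty1_{\{s_x(t)\neq s_x(t+\tau)\}}\,dt,
\]
we obtain
\[
\Big|\,h_x'(\tau)-2bK_x(\tau)-\eps\,\E_1\int_\tau^\infty1_{\{x\in Y_t\}}\,dt\,\Big|\leq b\,\E_2\ell_x .
\]
Integrate over $[0,\tau]$ and let $x\to\infty$ with $\tau$ fixed. By (E2), the site $x$ is untouched up to time $\tau$ with probability tending to one. Using \eqref{eq:pairsmall} and $\eps\,\E_1\ell_x\to1$, we find
\[
h_x(\tau)=\tau+2b\int_0^\tau K_x(u)\,du+o(1).
\]
On the other hand, comparing the two possible directions of a change of type gives
\[
h_x(\tau)=2I_x(\tau)+\E_1\int_0^\tau1_{\{s_x(t)=-1\}}\,dt=2I_x(\tau)+\tau+o(1).
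\]
Hence $I_x(\tau)=b\int_0^\tau K_x(u)\,du+o(1)$. Finally,
\[
\int_0^\infty K_x(u)\,du=\tfrac12\E_1\ell_x^2\to\frac1{\eps^2},\qquad
\int_\tau^\infty K_x(u)\,du\leq\E_1[\ell_x^2;\,\Delta_x>\tau].
\]
The last expression tends to $0$ as $\tau\to\infty$, uniformly in $x$, by Lemma \ref{lem:tight} and the exponential tail of $\ell_x$. Since $b/\eps^2=\xi/4$, this proves \eqref{eq:thick}.
\end{proof}

\subsection{The coexistence phase}

Let $a<b$. Then $\sigma=0$, $\eps=2b\rho$ and $\xi=1/(b\rho^2)$. Equation \eqref{eq:m2} becomes
\begin{equation}\label{eq:var}
\Var_\nu(N_T)=\frac1b\int_0^Td(t)\,dt .
\end{equation}
Proposition \ref{prop:master} with $\theta=0$ gives $1-2d(t)\geq0$, so the variance is at most $T/(2b)$. To see that this bound is asymptotically attained, we show that a site forgets its type. The argument is a variant of the randomization used for annihilating systems in \cite{BDD}.

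\begin{lemma}\label{lem:forget}
We have $d(t)\to1/2$ as $t\to\infty$.
\end{lemma}

\begin{proof}
Write $\chi_x(u)=1_{\{x\in Y_u\}}$ for the stationary process, and let
\[
\varphi(K)=\sup_{J}\,\E_\nu\exp\Big(-2b\int_J\chi_0(u)\,du\Big),
\]
where $J$ runs over bounded Borel sets of times of Lebesgue measure at least $K$.

\emph{Step 1: $\varphi(K)\to0$ as $K\to\infty$.} Fix $H\in\N$. By stationarity we may assume $J\subset[H+1,\infty)$. For integers $j\geq H+1$, let $U_j$ be the event that $\int_{j-H}^j\chi_{-2}(u)\,du\geq1$. By \eqref{eq:var} and Chebyshev's inequality, $\delta_H=\P_\nu(U_j^c)$ tends to $0$ as $H\to\infty$. Let $E_j$ be the event that the sites $0$ and $-1$ have no marks during $[j-H-1,j+1)$, except for
\begin{itemize}
\item one copying mark at $0$ during $[j-H-1,j-H)$, and
\item one selection mark at $-1$, at a time $u\in[j-H,j)$ with $\chi_{-2}(u)=1$.
\end{itemize}
The first mark makes $s_0$ equal to $s_{-1}$, and the second one flips $s_{-1}$. So $\chi_0=1$ throughout $[j,j+1)$ on $E_j$.

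Let $w_j\leq1$ be the measure of $J\cap[j,j+1)$. Restrict $j$ to a residue class modulo $H+2$ on which $\sum w_j\geq K/(H+2)$. Given the evolution of the sites $x\leq-2$, these events $E_j$ are independent, and $E_j$ has probability at least $c\,1_{U_j}$, where $c=ab\,e^{-2(a+b)(H+2)}$. With $c'=c(1-e^{-2b})$ and Markov's inequality for $\sum w_j1_{U_j^c}$, we get
\[
\E_\nu\exp\Big(-2b\int_J\chi_0\,du\Big)\leq\E_\nu\exp\Big(-c'\sum w_j1_{U_j}\Big)\leq2\delta_H+e^{-c'K/(2H+4)}.
\]
Let $K\to\infty$ and then $H\to\infty$.

\emph{Step 2: $\ell_n\to\infty$ in $\P_1$-probability as $n\to\infty$.} On the event of extinction, $\ell_n=0$ for large $n$. Hence $\liminf_n\E_2[e^{-\theta\ell_n}]\geq q(\{0,1\})=a/b$. For $\theta>b-a$, equation \eqref{eq:laplace} then forces $\E_1[e^{-\theta\ell_n}]\to0$.

\emph{Step 3.} Fix $n\geq1$, and let $B$ be the set of times in $[0,t]$ of the selection marks at $-n$. Follow the dual set of sites backwards from the site $0$ at time $t$, ignoring the marks in $B$. Let $A$ be this set at time $0$, and let $J$ be the set of times at which it contains $-n$. Each ignored mark at a time in $J$ contributes one extra factor, so that
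\[
s_0(t)=\prod_{x\in A}s_x(0)\prod_{u\in B\cap J}s_{-n-1}(u)s_{-n-2}(u).
\]
The types to the left of $-n$ do not depend on $B$. Averaging over $B$ alone therefore gives
\[
|1-2d(t)|=\big|\E_\nu[s_0(0)s_0(t)]\big|\leq\E_\nu\exp\Big(-2b\int_J\chi_{-n-1}(u)\,du\Big).
\]
The set $J$ depends only on marks at sites $x\geq-n$, so it is independent of $\chi_{-n-1}$. The marks in $B$ would change the dual only to the left of $-n$. Hence the measure of $J$ has the law of $\int_0^t1_{\{n\in Y_u\}}du$ under $\P_1$. It follows that
\[
\limsup_{t\to\infty}|1-2d(t)|\leq\P_1(\ell_n\leq K)+\varphi(K).
\]
Let $n\to\infty$ and then $K\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(c)]
Statement \eqref{eq:gamma} follows from \eqref{eq:var} and Lemma \ref{lem:forget}.

Since $W\geq0$, equation \eqref{eq:master} gives $Z'\leq(-\theta\rho+\theta^2/(4b))Z$. For $\theta=2b\rho$ we obtain
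\[
\P_\nu(N_T=0)\leq Z(T)\leq e^{-b\rho^2T}=e^{-T/\xi}.
\]
Suppose that $(-r,0]$ contains no interface at time $0$, and let $T=r/(2M)$. Apply (E2) to the interfaces to the left of this interval. By Markov's inequality, none of them reaches $0$ by time $T$ with conditional probability at least $1/2$. Interfaces to the right of $0$ have no influence on this site. Hence $\nu(Y\cap(-r,0]=\emptyset)\leq2\P_\nu(N_T=0)$, which proves \eqref{eq:holes}.

Now let $T\leq\xi$. For $t\leq T$ we have $\rho^2t\leq1/b$, so \eqref{eq:var} gives $\E_\nu N_t^2\leq3t/(2b)$. By \eqref{eq:m3},
\[
\E_\nu N_T^3\leq\int_0^T\Big(3\rho\,\frac{3t}{2b}+\frac{3\rho t}{b}\Big)dt\leq\frac{4\rho T^2}{b}.
\]
By the Cauchy--Schwarz inequality,
\[
\E_\nu N_T^2\leq\big(\E_\nu N_T\,\E_\nu N_T^3\big)^{1/2}\leq\frac{2\rho T^{3/2}}{\sqrt b}.
\]
Therefore
\[
\P_\nu(N_T>0)\geq\frac{(\rho T)^2}{\E_\nu N_T^2}\geq\frac{\rho\sqrt{bT}}{2}=\frac12\sqrt{T/\xi}.
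\]
By stationarity, $d(T)\leq d(t)+d(T-t)$ for $0\leq t\leq T$. Averaging over $t$ and using \eqref{eq:var} once more,
\[
d(T)\leq\frac{2b}{T}\,\E_\nu N_T^2\leq4\rho\sqrt{bT}=4\sqrt{T/\xi}.
\]
This proves \eqref{eq:sqrt}.
\end{proof}

\begin{remark}
Suppose that the types at the two ends of a time interval of length of order $\xi$ are asymptotically independent as soon as some interface passes in between. Then $W$ could be replaced by $\P_\nu(N_T=0)$ in \eqref{eq:master}. This suggests that, as $\eps\to0$, the rescaled process $(\eps N_{\xi t})_{t\geq0}$ converges to the local time at $0$ of a stationary reflected Brownian motion with negative drift. We have not proved this, and leave it as a conjecture.
\end{remark}

\end{document}
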